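\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\re}{Re}
\title{Aspherical 3-manifolds with boundary:\\ CAT(0) spines with prescribed cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a compact 3-manifold $M$ with non-empty boundary has a piecewise Euclidean, locally CAT(0) spine if and only if it is aspherical. Aitchison constructed such spines for cusped hyperbolic manifolds. Moreover:
\begin{description}
\item[(a)] If $\partial M$ consists of incompressible tori and Klein bottles, the interior of an aspherical $M$ has a complete locally CAT(0) metric with product ends, whose universal cover is a union of Euclidean half-spaces;
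\item[(b)] If $M$ is hyperbolic of finite volume, the flat metrics on all ends but one can be prescribed arbitrarily, regardless of the hyperbolic cusp shapes;
\item[(c)] Every knot or link group, and more generally every finitely generated 3-manifold group of cohomological dimension at most 2, acts freely and cocompactly on a CAT(0) complex of dimension at most 2.
\end{description}
The proof deforms the Ford complex through hyperbolic Dehn surgery space, and then cuts flat surfaces out of the deformed complex.
\end{abstract}

{\footnotesize 2020 MSC. Primary: 57K32, 20F67; Secondary: 57K30, 57M20}

\section{Introduction}

A compact 3-manifold with boundary collapses to a 2-complex, which carries all of its homotopy theory. The geometry supplied by geometrization is three-dimensional, and there is no evident reason for nonpositive curvature to survive the collapse. For groups in general a dimension can be lost in just this way: Brady and Crisp \cite{BC} give Artin groups of geometric dimension 2 and CAT(0) dimension 3. We show that this does not happen for 3-manifolds with boundary.

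Aitchison \cite{Ai} settled the case of cusped hyperbolic manifolds of finite volume. He projected the faces of the Ford complex to the cusp tori, and observed that the links of the resulting Euclidean complex are the polar duals of the Epstein--Penner polyhedra \cite{EP}. Rivin's theorem \cite{Ri} then gives the CAT(0) condition. The ends of his metric have the shapes of the hyperbolic cusps.

For general manifolds, the earlier results known to us give either curvature in dimension three or weaker properties in dimension two. Leeb \cite{Le} constructed nonpositively curved Riemannian metrics on Haken manifolds with boundary. Corson and Trace \cite{CT} constructed diagrammatically reducible spines, and Wise \cite{Wi2} spines with nonpositive immersions. Chemtov and Wise \cite{CW} showed that every spine of an aspherical 3-manifold has nonpositive towers.

There are two obstacles to gluing Ford spines along a torus decomposition. A cusp torus folds two-to-one onto the spine, so gluing two such spines does not in general give a locally finite complex. In addition, the two cusp shapes need not agree. Leeb adjusts shapes by using up some of the negative curvature in the cusps, but a Euclidean spine has none to spare: it is a union of flat surfaces.

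We remove both obstacles by expanding horospheres from only some of the cusps. Each remaining cusp then appears as a cone point of the Ford complex. A small Dehn surgery deformation opens the cone point into a neck. A cross-section of the neck can be filled with an embedded flat surface, and we show that the surgery parameter and the position of the cross-section together realize every flat metric. The main technical point is to find exactly flat cross-sections which vary continuously, although the combinatorics of the neck changes.

The spines we obtain depend on choices, so the canonicity in \cite{Ai} is not part of our extension. Our argument is also special to dimension three.

\section{Acknowledgement}

The Euclidean metric on the Ford complex and the identification of its links are Aitchison's. The two-dimensional version, used in Section~\ref{sec:seifert}, is due to Bowditch and Epstein \cite{BE}. The scheme of matching flat metrics piece by piece, using the free boundary, comes from Leeb \cite{Le}. Intersections of null half-spaces are the regular domains of Mess and Bonsante \cite{Bs}. The count in Lemma~\ref{lem:links} is of the kind used by Wise in his work on sectional curvature \cite{Wi1}. For actual Dehn fillings, the combinatorics dual to our necks was studied by Gu\'eritaud and Schleimer \cite{GS}.

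\section{Preliminaries and notation}

Manifolds need not be orientable. A \emph{spine} of a compact 3-manifold is a subpolyhedron of dimension at most 2 onto which it collapses. A \emph{complex} is a compact polyhedron of dimension at most 2, glued from Euclidean cells. The link $L_K(x)$ of a point $x\in K$ is a metric graph, of total length $|L_K(x)|$. The complex is locally CAT(0), or \emph{nonpositively curved}, exactly when no link contains a circle shorter than $2\pi$ \cite[II.5]{BH}. This condition passes to subpolyhedra. We use the Gauss--Bonnet formula \cite{BB}
\begin{equation}\label{eq:GB}
\sum_{x\in K}\bigl(2\pi-\pi\chi(L_K(x))-|L_K(x)|\bigr)=2\pi\chi(K).
\end{equation}

A \emph{flat surface} is a Euclidean torus or Klein bottle; flat metrics are considered up to isotopy. A \emph{slope} is a non-trivial element of the translation subgroup of its fundamental group, and the length of a slope is its translation length.

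\begin{defn}
A \emph{flat spine} of $N$ consists of a nonpositively curved complex $K$, a flat metric on $\partial N$, and a piecewise linear, locally isometric embedding $\varphi:\partial N\to K$ (not necessarily injective) whose mapping cylinder is $N$. Suppose that the components of $\partial N$ are divided into \emph{inputs} and \emph{outputs}, with at least one output. The spine is \emph{adapted} if $\varphi$ is injective on the union of the inputs.
\end{defn}

For an adapted spine, deleting the cylinders over the inputs leaves a copy of $N$ in which the inputs are subcomplexes of $K$. We often use this copy.

\begin{lem}\label{lem:glue}
Let $N_1,N_2$ have flat spines $K_1,K_2$, and glue them isometrically along a union $T$ of boundary components on which $\varphi_1$ is injective. Then $K=K_1\cup_{\varphi_2|T}K_2$ is a flat spine of the union. Two inputs of an adapted flat spine may likewise be glued to each other.
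\end{lem}

\begin{proof}
Delete the cylinder over $T$ from $N_1$. The cylinder over $T$ in $N_2$ can then be absorbed into a collar of $T$ in $N_1$. What remains is the mapping cylinder over $K$ of the other boundary components. Locally, $K$ is obtained from $K_2$ by attaching finitely many pieces of $K_1$ along convex flat discs. By Reshetnyak's gluing theorem \cite[II.11.1]{BH}, $K$ is nonpositively curved and both $K_i$ map to it locally isometrically. For the last assertion, delete both cylinders and apply the same theorem.
\end{proof}

\section{Statement of results}

\begin{thm}\label{thm:main}
A compact connected 3-manifold $M$ with non-empty boundary has a nonpositively curved piecewise Euclidean spine $K$ if and only if it is aspherical. If $M$ is aspherical and $\partial M$ consists of incompressible tori and Klein bottles, then $K$ can be chosen to be a flat spine, and:
\begin{itemize}
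\item The interior of $M$ has a complete, piecewise Euclidean, locally CAT(0) metric. It is the quotient of a metric product $\partial M\times[1,\infty)$ by isometric identification of pairs of polygons in $\partial M\times\{1\}$, and these polygons form $K$.
\item The singular set lies in the 1-skeleton of $K$, with cone angle $k\pi$ along an edge of degree $k\geq3$.
\item The universal cover is a union of Euclidean half-spaces.
\end{itemize}
\end{thm}

\begin{thm}\label{thm:hyp}
Let $N$ be compact, with interior hyperbolic of finite volume, and divide its boundary into inputs and at least one output. Choose any flat metric on each input and any slope on each output. For every sufficiently large $R$ there is an adapted flat spine in which the inputs have the chosen metrics and the chosen slopes have length $R$.

If an isometric reflection of $N$ preserves these data and leaves no input invariant, the spine can be chosen invariant under it.
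\end{thm}

\begin{cor}\label{cor:groups}
A finitely generated 3-manifold group acts freely and cocompactly on a piecewise Euclidean CAT(0) complex of dimension at most 2 if and only if its cohomological dimension is at most 2. In particular, all knot and link groups do so.
\end{cor}

\section{Ford domains}\label{sec:ford}

We model Minkowski space by the Hermitian forms
\[
x(s)=a|s_1|^2+2\re(b\bar s_1s_2)+c|s_2|^2,\qquad s\in\C^2,
\]
with quadratic form $-\det x=|b|^2-ac$. Then $\Hy^3$ is the set of positive forms of determinant 1. A vector $s\neq0$ determines the horoball $x(s)\leq1$, with Busemann function $\log x(s)$.

Take a finite set of at least two pairwise independent vectors $s$, and constants $k_s$. Put
\[
D=\{x: x(s)\geq k_s\text{ for all }s\},
\]
and let $Y\subset\partial D$ be the set where at least two equalities hold. The hyperplane $x(s)=k_s$ is null, and its quotient by its null direction is a Euclidean plane $F_s$. All the other functions $x(s')$ increase along this direction. So the corresponding facet of $D$ is the region above the graph of a convex piecewise linear function on $F_s$. This graph is an isometric copy of $F_s$ in $Y$, for which we use the same name. Sliding along null lines retracts $\partial D$ onto $Y$.

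\begin{lem}\label{lem:Y}
The space $Y$ is CAT(0). Suppose that the data defining $Y_n$ converge to those defining $Y$, and that $y_n,y_n'\in Y_n$ converge to $y,y'$. Then $d_{Y_n}(y_n,y_n')\to d_Y(y,y')$.
\end{lem}

\begin{proof}
Translating in a fixed timelike direction onto $\partial D$, and then sliding, retracts $\R^4$ onto $Y$. So $Y$ is contractible. The links are those found in \cite{Ai}. Away from vertices they are unions of arcs of length $\pi$ with common endpoints. At a vertex, the link is the dual graph of the ideal polyhedron spanned by those $s$ for which equality holds, with the exterior dihedral angles as edge lengths. By Rivin's theorem \cite{Ri}, each face of this graph has length $2\pi$ and every other circle in it is longer. Thus $Y$ is CAT(0).

Geodesics in $Y_n$ have a bounded number of segments, so a subsequence converges to a path in $Y$ of the limiting length. Conversely, a geodesic of $Y$ is a chain of segments in planes $F_s$, which we copy into $Y_n$. The gaps between the copies can be closed by short paths, because the retractions $\R^4\to Y_n$ are uniformly Lipschitz.
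\end{proof}

Now let $d$ be a function on a hyperbolic 3-manifold which is locally the minimum of finitely many Busemann functions. Its \emph{Ford complex} is the set where two or more of them attain the minimum. In a chart, the map $x\mapsto e^{-d(x)}x$ identifies the manifold with an open subset of $\partial D$, where all $k_s=1$. It takes the Ford complex into $Y$ and geodesics asymptotic to $s$ into null lines, and it identifies the horosphere $x(s)=1$ isometrically with $F_s$. The determinant of the image point is $e^{-2d}$.

This makes the Ford complex piecewise Euclidean and locally CAT(0). Using horoballs at every cusp of $N$ gives Aitchison's flat spine, and proves Theorem~\ref{thm:hyp} when there are no inputs.

\section{Balanced networks}

\begin{defn}
A \emph{network} is a finite connected graph, with an oriented Euclidean line $\gamma_p$ for each vertex $p$, and for each edge $e=pq$ a Euclidean plane containing copies of $\gamma_p$ and $\gamma_q$. A \emph{configuration} consists of points $x_p\in\gamma_p$ and, in the plane of each edge $e=pq$, an oriented line $m_e$ through $x_p$ and $x_q$. We require $\gamma_p$ and $\gamma_q$ to cross $m_e$ transversally in the same direction. Reversing $e$ reverses $m_e$.

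Let $l_e$ be the signed distance from $x_p$ to $x_q$ along $m_e$. Let $\beta_{e,p}\in(0,\pi)$ be the angle between $\gamma_p$ and $m_e$, with $e$ directed away from $p$. The configuration is \emph{balanced} if
\[
\sum_{e}\beta_{e,p}=\pi\qquad\text{at every vertex }p.
\]
\end{defn}

The lines $m_e$ are part of the data because we allow $l_e=0$. The sum $\beta_{e,p}+\beta_{e,q}$ depends only on the angle between $\gamma_p$ and $\gamma_q$. Hence the sum $B$ of all the angles does not change when the configuration moves.

\begin{lem}\label{lem:net}
Suppose that a balanced configuration has all $l_e\geq0$, and that the edges with $l_e=0$ form a forest. Then:
\begin{enumerate}
\item it lies on a smooth arc of balanced configurations along which every $x_p$ has positive velocity;
\item every sufficiently close network, with the same graph and the same $B$, has a balanced configuration close to the given one.
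\end{enumerate}
\end{lem}

\begin{proof}
The unknowns are the positions $x_p$ and the directions of the $m_e$. There is one incidence equation for each edge and one balance equation for each vertex. Since $B$ is fixed, one balance equation is redundant, so there is one more unknown than there are equations.

Let $v_p$ be the velocity of $x_p$. Let $\theta_e$ be the rate at which $m_e$ turns towards the positive direction of $\gamma_p$, so that $\theta_{\bar e}=-\theta_e$. The linearized equations are
\[
l_e\theta_e=v_q\sin\beta_{e,q}-v_p\sin\beta_{e,p},\qquad \sum_{e\text{ from }p}\theta_e=0.
\]
On each tree $\tau$ of the forest, counting isolated vertices as trees, the first equations make $v$ a multiple $r_\tau$ of a fixed positive vector. They also determine $\theta_e$ when $l_e>0$. Adding the second equations over $\tau$ gives
\[
\sum_{\tau'\neq\tau}(a_{\tau'\tau}r_{\tau'}-a_{\tau\tau'}r_\tau)=0,
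\]
where $a_{\tau\tau'}\geq0$ is positive exactly when an edge joins $\tau$ to $\tau'$. This is the equation for a stationary measure of an irreducible Markov chain. Its solutions are the multiples of one positive vector. For each solution, the remaining vertex equations determine $\theta$ uniquely on the forest.

The kernel is therefore a line spanned by a solution with all $v_p>0$, and the differential is onto. Both statements follow from the implicit function theorem.
\end{proof}

\section{Blunt cores and their caps}\label{sec:cores}

In this section $S$ is a flat surface forming a boundary component of a 3-manifold $V$, and $A\subset V$ is a nonpositively curved complex with $A\cap\partial V=S$. Every link of $A$ is a graph in a 2-sphere; at points of $S$ we add a hemisphere outside $V$.

\begin{defn}
A \emph{blunt core}, or simply a \emph{core}, is a compact polyhedron $C$ with $S\subset C\subset A$, such that $S\subset C$ is a homotopy equivalence and $|L_C(x)|\geq\pi$ for all $x\in C$.
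\end{defn}

We make two standing assumptions:
\begin{description}
\item[(A1)] $A$ is itself a core;
\item[(A2)] every closed geodesic of $A$ lies in $S$.
\end{description}

\begin{lem}\label{lem:links}
Every link of a core $C$ is connected, and each of its complementary regions in the sphere has perimeter $2\pi$. Thus the link is either a tree of length $\pi$, or a graph without leaves whose regions are bounded by embedded circles. Moreover, $C$ is locally convex in $A$.
\end{lem}

\begin{proof}
For a connected graph $L$ in the sphere, with regions of perimeters $p_j$, Euler's formula gives
\[
\pi\chi(L)+|L|=2\pi+\tfrac12\sum_j(p_j-2\pi).
\]
For a tree this equals $\pi+|L|$. If $L$ contains a circle, so does the boundary of every region, and then all $p_j\geq2\pi$. Add over the components of $L_C(x)$ and use $|L_C(x)|\geq\pi$. The term of $x$ in \eqref{eq:GB} is at most zero, and vanishes only if the link is connected and all perimeters are $2\pi$. Since $\chi(C)=0$, every term vanishes.

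An arc of $L_A(x)$ crossing a region of $L_C(x)$ can be closed up by a path of length at most $\pi$ along the boundary of that region. The resulting loop is essential in $L_A(x)$, so the arc has length at least $\pi$. This is local convexity.
\end{proof}

In particular the universal cover $\widetilde C$ is convex in $\widetilde A$.

\begin{defn}
A point of $C$ is \emph{free} if its link is a tree. The free points form a closed graph $G(C)$, disjoint from $S$, whose edges leave each free point in the directions of the leaves. The \emph{cap} $S(C)$ is the boundary surface created by cutting $V$ open along $C$.
\end{defn}

The cap has one point over $x$ for each region of $L_C(x)$ inside $V$, so it is flat by Lemma~\ref{lem:links}. A regular neighbourhood of $C$ is homotopy equivalent to its boundary component $S$, and so is a product \cite[Theorem 10.2]{He}. The cut-open manifold is therefore a copy of $V$, with $S(C)$ in place of $S$.

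The map $S(C)\to C$ is an onto piecewise isometry, at most two-to-one over open faces, and
\[
\area S(C)=2\area C-\area S.
\]
Since the universal cover of $S(C)$ is a Euclidean plane,
\begin{equation}\label{eq:growth}
\area\bigl(\widetilde C\cap B(x,r)\bigr)\geq\tfrac12\pi r^2\qquad(x\in\widetilde C,\ r>0).
\end{equation}
Conversely, for any polyhedron, \eqref{eq:growth} for small $r$ says that the link at $x$ has length at least $\pi$.

\begin{lem}\label{lem:compact}
The set of cores is compact in the Hausdorff metric, and area is continuous on it.
\end{lem}

\begin{proof}
Triangulate $A$. A core meets each triangle in a convex polygon. This polygon has no corner in the open triangle, since the link there would be shorter than $\pi$. So it has at most six corners. A limit of cores is therefore a polyhedron, and the areas converge. The limit contains $S$, has convex preimage in $\widetilde A$, and satisfies \eqref{eq:growth}. Hence it is a core.
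\end{proof}

\begin{lem}\label{lem:free}
If $C\neq S$ is a core, then $G(C)$ is non-empty and connected, and no smaller core contains it.
\end{lem}

\begin{proof}
In a link without leaves, every point is at distance at least $\pi$ from some other point. So geodesics of $\widetilde C$ extend past every point which is not free. Given $x\notin\widetilde S$, extend the shortest geodesic from $\widetilde S$ to $x$ as far as possible. The distance from $\widetilde S$ grows at least linearly and is bounded, so the geodesic ends at a free point. Thus $G(C)$ is non-empty. By convexity, any core containing $G(C)$ contains $C$.

The graph $G(C)$ lifts homeomorphically to $S(C)$. The angle there between consecutive edges is the length of an arc in a tree of length $\pi$, and so is at most $\pi$. By Gauss--Bonnet, each complementary region is either a disc, or an annulus or M\"obius band with geodesic boundary.

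A region of the second kind is foliated by closed geodesics. Away from free points, the map $S(C)\to C$ is a local isometric embedding, by Lemma~\ref{lem:links}. These geodesics therefore map to closed geodesics of $A$, which lie in $S$ by (A2). The boundary of the region then lies in $S$ as well. This is impossible, since it consists of free points. So all regions are discs, and $G(C)$ is connected.
\end{proof}

\begin{lem}\label{lem:push}
If $C\neq S$ is a core, one obtains smaller cores by removing suitable arbitrarily small neighbourhoods of $G(C)$.
\end{lem}

\begin{proof}
Triangulate $C$. No triangle has two free edges, since the link at their common vertex would be too short. We form a network as follows. It has a vertex for each non-free half-edge issuing from a vertex $x$ of $G(C)$; its line is the line of that half-edge, oriented away from $x$. It has two kinds of edges, each with the plane of a triangle:
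\begin{itemize}
\item a triangle $xyz$ with free edge $xy$ joins the half-edges $xz$ and $yz$;
\item a corner at $x$ between two non-free half-edges joins those half-edges.
\end{itemize}
The edges of the second kind form a forest, consisting of the trees $L_C(x)$ with their leaves removed. The network is connected by Lemma~\ref{lem:free}.

Put each point $x_p$ at the corresponding vertex $x$. Regard $p$ as a vertex of $L_C(x)$, and let $\beta_{e,p}$ be the total length of the branch of this tree at $p$ which begins with $e$. These angles add up to $\pi$ at $p$. For an edge of the first kind they are realized by the line $xy$. For a corner $e=pq$ of angle $\theta$ we have $\beta_{e,p}+\beta_{e,q}=\pi+\theta$, so they are realized by a line through $x$ which supports the corner. This is a balanced configuration to which Lemma~\ref{lem:net} applies.

Move all the points a little in the positive direction, keeping the balance, and remove the parts of $C$ cut off by the new segments. The removed set is the mapping cylinder of a map from the network to $G(C)$ which collapses trees. So the homotopy type is unchanged. Every new link is an arc or a star of length $\pi$.
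\end{proof}

\begin{prop}\label{prop:chain}
The cores are totally ordered by inclusion. For each number $\alpha$ between $\area S$ and $\area S(A)$ there is exactly one core whose cap has area $\alpha$.
\end{prop}

\begin{proof}
Given cores $C,C'$, take a core $C''$ of least area containing both. We may assume $C''\neq S$. By Lemma~\ref{lem:push}, $G(C'')$ meets one of them, say $C$. At a point $x\in G(C'')\cap C$, the link $L_C(x)$ has length at least $\pi$ and lies in a tree of length $\pi$. So $C$ and $C''$ coincide near $x$. Thus $G(C'')\cap C$ is open and closed in $G(C'')$, and Lemma~\ref{lem:free} gives $C=C''\supset C'$.

Distinct nested cores have different areas. Finally, among the cores with $\area S(C)\geq\alpha$ take the smallest. By Lemma~\ref{lem:push}, its cap has area exactly $\alpha$.
\end{proof}

\begin{lem}\label{lem:drill}
Suppose that $A$ lies in an adapted flat spine $K$ of $V$, that $S$ is an input, and that $A$ misses the other inputs. For every core $C$ there is an adapted flat spine in which $S$ is replaced by $S(C)$, with the other boundary metrics unchanged.
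\end{lem}

\begin{proof}
Cut $V$ open along $C$, and let $K'$ be the preimage of $K$. It contains $S(C)$. The arcs of the mapping cylinder over the outputs lift, and exhibit the cut-open manifold as a mapping cylinder over $K'$.

A new link of $K'$ consists of the boundary circle of a region of $L_C(x)$, which has length $2\pi$, together with the part of $L_K(x)$ inside that region. Any other embedded circle in it passes exactly once over some edge outside $L_C(x)$. Its image in $L_K(x)$ is therefore essential, and has length at least $2\pi$. So $K'$ is nonpositively curved. The circles of directions of the outputs remain embedded and of length $2\pi$, so the outputs still map locally isometrically.
\end{proof}

\section{Deformation of the Ford complex}\label{sec:deform}

Let $N$ be as in Theorem~\ref{thm:hyp}, and let $\Gamma$ be its lattice, enlarged by the reflection if there is one. All choices below are made once in each $\Gamma$-orbit of cusps and transported by $\Gamma$. We use horoballs only at the output cusps, chosen so that the given slopes have length 1.

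Put
\[
E_w=\begin{pmatrix}0&w/4\\1&0\end{pmatrix},\qquad
s_w(\zeta)=\exp(\zeta E_w)\binom10=\Bigl(\cosh\frac{\zeta\sqrt w}2,\ \frac2{\sqrt w}\sinh\frac{\zeta\sqrt w}2\Bigr).
\]
Both are holomorphic in $w$, and $s_0(\zeta)=(1,\zeta)$.

At the $i$th input, with group $\Lambda_i$, choose coordinates in which the translations are matrices $\exp(\lambda E_0)$. For a Klein bottle, arrange that the glide axes in the $\zeta$-plane are parallel to $\R$. The output horoballs are given by vectors $\sqrt m\,(1,\zeta)$, and we scale the coordinates so that the least value of $m$ is 1. We call the points $z$ with $m=1$ \emph{sites}. They form finitely many $\Lambda_i$-orbits, and all other values of $m$ are bounded away from 1.

Take a parameter $w_i\in\C$ for each torus input and $w_i\in\R$ for each Klein bottle input, and write $w=(w_i)$.

\begin{lem}\label{lem:rep}
For small $w$ there are representations $\rho_w$ of $\Gamma$, smooth in $w$ and starting at the inclusion, in which the output cusps remain parabolic. After a conjugation depending on $i$ and smoothly on $w$, the elements of $\Lambda_i$ act as matrices $\exp(\lambda(w)E_{w_i})$, composed with complex conjugation in the case of glides.
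\end{lem}

\begin{proof}
Let $\Gamma_0$ be the orientation-preserving subgroup of $\pi_1N$. We use Thurston's theorem in the following form \cite{Th}, \cite[Appendix B]{BP}: the traces of one primitive element from each cusp of $\Gamma_0$ are holomorphic local coordinates on the character variety, near the character of the complete structure.

Choose a primitive translation $\mu\in\Lambda_i$, real in the Klein bottle case. Require its trace to be $\pm2\cosh(\mu\sqrt{w_i}/2)$, and transport this condition by $\Gamma$, taking complex conjugates when orientation is reversed. This is consistent for a Klein bottle because $\mu$ and $w_i$ are real. Require the outputs to remain parabolic. The resulting character is fixed by $\Gamma/\Gamma_0$. Since the representation has trivial centralizer, it extends to $\Gamma$, smoothly in $w$.

The matrices $\pm\rho_w(\mu)$ and $\exp(\mu E_{w_i})$ have the same trace, and $(1,0)$ is a cyclic vector for both. So they are conjugate by a matrix close to the identity and smooth in $w$. The other elements of $\Lambda_i$, with glides composed with complex conjugation, centralize this matrix. Hence they have the stated form.
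\end{proof}

Deform the output horoballs so that the slopes keep length 1. The horoball of a site $z$ is then given by a vector
\[
s_z=\sqrt{m_z(w)}\;s_{w_i}(\zeta_z(w)),\qquad m_z(0)=1,\quad\zeta_z(0)=z,
\]
where $m_z$ and $\zeta_z$ are smooth, and $m_z$ depends only on the orbit of $z$.

Fix a value $\omega^0$ of the parameter, not necessarily small, and numbers $t_i^->|\omega_i^0|/4$. From now on
\[
w=\eps\omega,\qquad\sigma=(\eps,\omega),\qquad\sigma^0=(0,\omega^0),
\]
with $\eps\geq0$ and $\sigma$ close to $\sigma^0$.

\subsection*{The deformed manifold}

Let $\eps>0$. For $\zeta\in\C$ and $u>|w_i|/4$, define $x_{\zeta,u}\in\Hy^3$ by
\[
x_{\zeta,u}\bigl(\exp(\zeta E_{w_i})s\bigr)=u^{-1/2}\bigl(|s_1|^2+u|s_2|^2\bigr).
\]
For $w_i=0$ these are the usual cusp coordinates, with height $u^{-1/2}$. Otherwise they are tube coordinates about the common axis of the matrices $\exp(\zeta E_{w_i})$, which is reached at $u=|w_i|/4$. In either case $\Lambda_i$ acts by Euclidean motions of $\zeta$.

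As in the proof of the Dehn surgery theorem \cite{Th,BP}, $\rho_w$ is the holonomy of a hyperbolic structure with the following properties. It is smoothly close to the original structure on a fixed compact part. Its output cusps are complete. Its $i$th input end, which we truncate, is $\{\eps t_i^-\leq u\leq u_0\}/\Lambda_i$, for a small constant $u_0$.

In this end $|w|=O(u)$. For bounded $\eta=\zeta_z(w)-\zeta$ we have
\begin{equation}\label{eq:buse}
u^{1/2}x_{\zeta,u}(s_z)=1+u|\eta|^2+\tfrac14\re(w_i\eta^2)+(m_z(w)-1)+O(u^2).
\end{equation}
The quadratic part is at least a fixed positive multiple of $u|\eta|^2$, and $m_z(w)-1=O(u)$. We may therefore choose $\varrho$ large, and then $u_0$ small, so that the minimum of $\log x_{\zeta,u}(s_z)$ over the sites with $|\eta|\leq\varrho$ is attained only where $|\eta|\leq\varrho/2$. Define $d$ in the end to be this minimum.

On the compact part, cover by finitely many charts. In each chart only finitely many output horoballs come close to minimizing the Busemann function when $w=0$. Define $d$ as the minimum over their deformations. For small $\eps$ the omitted horoballs do not matter, so these definitions agree on overlaps. They also agree with the definition in the input ends, since for small $u_0$ only sites can minimize near $u=u_0$. Deep in an output cusp, $d$ is the Busemann function of that cusp. Thus $d$ has a Ford complex in the sense of Section~\ref{sec:ford}.

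Put $h=e^{-2d}/\eps$. By \eqref{eq:buse}, $h=(u/\eps)(1+O(u))$ in the input ends, and its level surfaces are graphs over $\zeta$. Truncate each input end at a fixed level $h=t_i>t_i^-$.

Follow the geodesic from any remaining point towards a minimizing horoball. That horoball at once becomes the only minimizer and stays so, and $d$ decreases at unit speed. The geodesic cannot reach a truncating surface: $h$ increases while it stays in one end, and once it has left that end, $d$ is bounded above independently of $\eps$. So it runs into an output cusp. These geodesics show that
\begin{equation}\label{eq:cyl}
\parbox{0.82\textwidth}{$N$ is the mapping cylinder of a map from the outputs onto the union of the truncated Ford complex and the truncating surfaces.}
\end{equation}

\subsection*{The neck}

Multiply all Euclidean lengths by $1/\eps$, so that the output slopes have length $1/\eps$. In the $i$th input end write
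\[
e^{-d}x=|s_1|^2+\eps y,\qquad y=(a,b,c).
\]
The form $y$ is bounded when $\zeta$ and $u/\eps$ are bounded. The inequality $(e^{-d}x)(s_z)\geq1$ becomes $f_z(y)\geq0$, where $f_z$ is affine and
\begin{align}
f_z(y)&=a+2\re(bz)+c|z|^2+\tfrac14\re(\omega_iz^2)+\nu_z(\omega)+O(\eps),\label{eq:f}\\
h&=c+\eps(ac-|b|^2).\notag
\end{align}
Here $\nu_z$ is the derivative of $m_z$ at 0. The functions $f_z$, and the affine action of $\Lambda_i$ on $y$, extend smoothly to $\eps=0$.

Let $X_\sigma$ denote the Ford complex in this end, and $F_z$ the plane of the site $z$. For $\eps=0$, define $X_\sigma$ by the inequalities $f_z\geq0$ in the region $c>t_i^-$, modulo $\Lambda_i$. It then lies in the 3-manifold $\partial D/\Lambda_i$. In a bounded range of $y$, with $h$ bounded away from $t_i^-$, only a fixed finite set of sites matters, by \eqref{eq:buse}. So Lemma~\ref{lem:Y} applies to the whole family $X_\sigma$, including $\eps=0$.

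When $\eps=0$, the slice $c=t$ of $\partial D$ is a graph over the $b$-plane, with metric $|db|^2$. It is tiled by compact convex polygons, each projecting isometrically to its plane $F_z$. Replacing $z$ by $z+\lambda$ in \eqref{eq:f} shifts $b$ by $t\bar\lambda+\omega_i\lambda/4$. So the slice is a flat surface, with the metric $g(\omega_i,t)$ given by
\begin{equation}\label{eq:g}
|\lambda|_{g(\omega_i,t)}=\bigl|t\lambda+\tfrac14\bar\omega_i\bar\lambda\bigr|.
\end{equation}
The maps $\lambda\mapsto t\lambda+\bar\omega_i\bar\lambda/4$ with $t>|\omega_i|/4$ are precisely the positive definite symmetric linear maps of the plane. The diagonal ones are those with $\omega_i$ real. Hence $(\omega_i,t)\mapsto g(\omega_i,t)$ is a homeomorphism onto the space of all flat metrics on the input.

\section{Prescribed cusps: existence}\label{sec:exist}

We now prove Theorem~\ref{thm:hyp}. Choose $\omega^0$ and $t_i^0$ so that the prescribed metrics are $g(\omega_i^0,t_i^0)$, and choose $t_i^-$ between $|\omega_i^0|/4$ and $t_i^0$. We work in one input end at a time, and call $h$ the height.

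Call a compact interval $J\subset(t_i^-,\infty)$ \emph{regular} if it contains the height of no vertex of $X_{\sigma^0}$. Suppose that $X_\sigma$ has no vertices in some range of heights, and is there the product of a level graph with an interval. This graph is a network: the lines are the edges of $X_\sigma$, oriented downwards, and the planes are its faces. A balanced configuration within this range of heights gives a graph of straight segments in $X_\sigma$, which we call a \emph{balanced graph}.

\begin{lem}\label{lem:regular}
If $J$ is regular and has non-empty interior, then for all $\sigma$ close to $\sigma^0$ the complex $X_\sigma$ contains a balanced graph with heights in $J$.
\end{lem}

\begin{proof}
It suffices to find such graphs along a subsequence of any sequence $\sigma_n\to\sigma^0$. We may assume that the complexes $X_{\sigma_n}$ have a fixed combinatorial type over $J$, and that their vertices converge. Choose $t$ in the interior of $J$, different from the heights of the limit points. Near height $t$, the complex $X_{\sigma_n}$ is the product of a fixed graph $H$ with an interval of definite size. Its lines and planes converge to a limiting network on $H$. Slicing this network by $c=t$ gives a configuration.

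This configuration is balanced. Indeed, consider only the sites which meet at a vertex $p$ of $H$. The slices of their facets tile the $b$-plane around $x_p$, with angles $\beta_{e,p}+\beta_{e',p}$ for consecutive edges $e,e'$. These angles add up to $2\pi$.

The edges of length zero lie over points where the slice crosses an edge of $X_{\sigma^0}$. The crossing is transverse, since a horizontal edge would have a vertex at height $t$. The sites meeting at such a point lie on a circle, so each has a tile with a non-degenerate corner there. No tile is therefore enclosed by edges of length zero, and these edges form a forest.

Finally, $\beta_{e,p}+\beta_{e,q}$ is $\pi$ minus the signed angle between $\gamma_p$ and $\gamma_q$. The lines around a site $z$ all lie in the plane $F_z$, so these signed angles add up to a multiple of $2\pi$. By continuity, $B$ has its limiting value for all large $n$. Lemma~\ref{lem:net}(2) now applies.
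\end{proof}

Choose regular intervals with
\[
t_i^-<J_1<J_2<t_i^0<J_3<J_4,
\]
and for each $\sigma$ near $\sigma^0$ choose balanced graphs $G_1,\dots,G_4$ in them. We do not require these choices to be continuous in $\sigma$.

The graph $G_1$ bounds a convex polygon in each plane $F_z$ that it meets. Discard the part of $X_\sigma$ below $G_1$ and attach these polygons. They form a closed surface $S$. At a vertex of $G_1$ with angles $\beta_1,\dots,\beta_k$, where $k\geq3$, the new link is a wheel. Its spokes have lengths $\pi-\beta_j$, and its rim edges have lengths $\beta_j+\beta_{j+1}$. The rim has length $2\pi$, so $S$ is flat. A circle through spokes $j$ and $j'$ uses at least $\beta_j+\beta_{j'}$ of the rim, so its length is at least $2\pi$. Thus the new complex is nonpositively curved.

The graph $G_1$ is isotopic to a level graph in a product region, and $S$ takes the place of the level surface. Hence, for $\eps>0$, statement \eqref{eq:cyl} shows that doing this in every input end gives an adapted flat spine $K_\sigma$ of $N$.

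For $\eps\geq0$ and $j=2,3,4$, let $C_j$ be the union of $S$ with the part of $X_\sigma$ between $G_1$ and $G_j$. Put $A_\sigma=C_4$.

\begin{lem}
The complex $A_\sigma$ satisfies (A1) and (A2), and $C_2,C_3$ are cores in it.
\end{lem}

\begin{proof}
The links of $C_j$ along $G_j$ have length $\pi$, and its other links contain circles. The region between two level surfaces is a product. Sliding along null lines retracts it onto the union of the lower surface and the part of $X_\sigma$ that it contains. So $S\subset C_j$ is a homotopy equivalence.

A closed geodesic of $A_\sigma$ not contained in $S$ lifts to an axis parallel to an axis in $\widetilde S$. By the flat strip theorem \cite[II.2.13]{BH}, a flat strip then leaves $\widetilde S$ along a line. This line lies in the lift of $G_1$, and so passes through one of its vertices. There the strip gives a path of length $\pi$ in the wheel, joining two points of the rim through the hub. But such a path has length $2\pi-\beta_j-\beta_{j'}>\pi$.
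\end{proof}

Let $\alpha_i^0$ be the area of the prescribed metric. The cap of a core $C$ is tiled by the convex polygons $C\cap F_z$. Comparing these with sublevel sets of $h$ shows that $\area S(C_2)$ and $\area S(C_3)$ lie on opposite sides of a fixed neighbourhood of $\alpha_i^0$, for all $\sigma$ near $\sigma^0$. For $\alpha$ in this neighbourhood, Proposition~\ref{prop:chain} gives a unique core $C(\sigma,\alpha)$ whose cap has area $\alpha$. It lies between $C_2$ and $C_3$. Let $\Phi_i(\sigma,\alpha)$ be the flat metric on its cap.

\begin{lem}\label{lem:cont}
The map $\Phi_i$ is continuous, including at $\eps=0$.
\end{lem}

\begin{proof}
Let $(\sigma_n,\alpha_n)\to(\sigma,\alpha)$, and put $Z_n=C(\sigma_n,\alpha_n)$. Fix a level between $J_1$ and $J_2$. Above this level, $Z_n$ consists of a bounded number of convex polygons, each with a bounded number of corners. Pass to a subsequence along which these converge. Let $Z$ be the union of their limit with the part of $A_\sigma$ below the level.

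By Lemma~\ref{lem:Y}, $Z$ is locally convex, and \eqref{eq:growth} passes to the limit for small $r$. Also $Z$ is connected and contains $S$. So it is a core. The tiles of $S(Z_n)$ converge to those of $S(Z)$, apart from tiles whose area tends to zero. Hence $S(Z)$ has area $\alpha$, and $Z=C(\sigma,\alpha)$.

It remains to compare the metrics $g_n$ of $S(Z_n)$ with the metric $g$ of $S(Z)$. Represent a translation $\lambda$ by a closed geodesic of $S(Z)$ which avoids the vertices of $Z$ and the limits of vertices of $X_{\sigma_n}$ and $Z_n$. Its segments inside tiles can be copied, with small error, into $S(Z_n)$.

Consider a point $x$ at which the geodesic changes tile. Near $x$, the complex $Z$ is a book. The geodesic passes from one page to the next in cyclic order, or to the back of the same page if there is only one. No vertices approach $x$, so near $x$ the pair $(X_{\sigma_n},Z_n)$ is the product of an interval with a transverse section. The section of $X_{\sigma_n}$ is a planar tree. The section of $Z_n$ is a subtree, because nearby points of $Z_n$ are joined by short geodesics in $Z_n$. This subtree converges to the star formed by the pages. Walking around it from one long leg to the next gives a path in $S(Z_n)$ which joins the two copied segments, and whose length tends to zero.

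Thus $\limsup|\lambda|_{g_n}\leq|\lambda|_g$ for every $\lambda$. Any limit of the quadratic forms $g_n$ is therefore at most $g$. Since the areas converge, it has the same determinant as $g$, and so equals $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
For $\eps=0$, a level $c=t$ which avoids the vertices is a balanced graph, and the cap of the core below it is the slice with metric \eqref{eq:g}. By continuity, $\Phi_i(0,\omega,\alpha)=g(\omega_i,t)$ for all $\alpha$, where $t$ is determined by the area.

Taking all inputs together, we have a continuous family of maps
\[
\Phi_\eps:(\omega_i,\alpha_i)_i\longmapsto\bigl(\Phi_i(\eps,\omega,\alpha_i)\bigr)_i,
\]
defined on a fixed closed ball about $(\omega_i^0,\alpha_i^0)_i$. The map $\Phi_0$ is a homeomorphism onto a neighbourhood of the prescribed metrics, and takes the centre of the ball to them. By invariance of degree, the image of $\Phi_\eps$ contains the prescribed metrics for every sufficiently small $\eps$.

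Take $\eps=1/R$, and apply Lemma~\ref{lem:drill} to $K_\sigma$ and the resulting cores, one in each input end. This gives the required spine. If there is a reflection, it preserves the deformed structure and the function $d$. The remaining changes are made in pairs of ends which it interchanges, so the spine is invariant.
\end{proof}

\section{Seifert pieces}\label{sec:seifert}

Seifert fibrations are understood in the general sense of \cite{Bo}, so the base orbifold may have mirrors.

\begin{prop}\label{prop:seifert}
Let $N$ be Seifert fibred over an orbifold $\mathcal O$ with $\chi(\mathcal O)<0$, and divide its boundary into inputs and at least one output. Choose flat metrics on the inputs in which the regular fibre $f$ has a common length. On each output choose a slope not parallel to $f$. For every sufficiently large $R$ there is an adapted flat spine with the chosen input metrics, in which the chosen slopes have length $R$.
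\end{prop}

\begin{proof}
Realize the interior of $N$ as $(\Hy^2\times\R)/\pi_1N$. The action on $\Hy^2$ factors through a group of finite coarea, and the action $\psi$ on $\R$ has $f$ translating by the given length. We may alter $\psi$ by any cocycle of $\pi_1\mathcal O$ with coefficients in $\R$, twisted by the linear part of $\psi$. The quotient remains the same manifold.

The flat metric on an input amounts to an action on the fibre direction together with a length for the corresponding horocycle in $\mathcal O$. Let $\partial_{\rm in}$ be the part of $\partial\mathcal O$ under the inputs. Since there is an output, duality gives $H^2(\mathcal O,\partial_{\rm in})=0$ for these coefficients. So $H^1(\mathcal O)\to H^1(\partial_{\rm in})$ is onto, and we can choose $\psi$ to agree with the given actions on all inputs.

At an output whose horocycle has length $\ell$, the chosen slope has length $(n^2\ell^2+v^2)^{1/2}$. Here $n\neq0$ is a constant, and $v$ is the translation length of the slope under $\psi$. For large $R$, choose $\ell$ so that this length is $R$. Then $\ell\to\infty$ as $R\to\infty$.

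We now have horocycles at all cusps, which need not be disjoint. Let $\mathcal T\subset\Hy^2$ be their Ford tree. Measure each edge by projecting it to either adjacent horocycle; the two lengths agree by symmetry \cite{BE}. Each horocycle then maps isometrically to a line in $\mathcal T$. The group $\pi_1N$ acts freely on $\mathcal T\times\R$, since a point stabilizer would be finite and $\pi_1N$ is torsion-free. The quotient is a flat spine with the required lengths.

Fix disjoint neighbourhoods of the input cusps. For large $R$, every point on their boundaries is closer to an output horoball than to the input horoball. So the Ford regions of the inputs lie inside these neighbourhoods. The input lines in $\mathcal T$ are then pairwise disjoint, and the spine is adapted.
\end{proof}

\section{Assembly of the spine}

We use the characteristic decompositions and Thurston's hyperbolization theorem in the forms given in \cite[\S\S3--4]{Bo}, which include non-orientable manifolds. We first treat pieces with boundary of negative Euler characteristic.

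\begin{prop}\label{prop:double}
Let $N$ be compact and aspherical, with incompressible boundary and with no essential torus or Klein bottle. Suppose that some boundary component has $\chi<0$, and that $N$ is not an $I$-bundle over a closed surface. Prescribe flat metrics on any set of boundary components with $\chi=0$. Then $N$ is the mapping cylinder of a piecewise linear map from a compact subsurface of $\partial N$ onto a nonpositively curved complex. The subsurface contains the chosen components, and the map embeds them disjointly and locally isometrically.
\end{prop}

\begin{proof}
Let $\Sigma$ be the union of the boundary components with $\chi<0$. The characteristic submanifold of $N$ contains no whole component of $\Sigma$, since $N$ is not an $I$-bundle. So each component contains an essential simple closed curve $\gamma$ such that the boundary of any essential annulus or M\"obius band can be isotoped off $\gamma$.

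Choose a pants decomposition $P$ of $\Sigma$ all of whose curves cross these curves $\gamma$ essentially. It can be built one curve at a time. Indeed, in a hyperbolic metric on $\Sigma$, each complementary piece meets the geodesic representative of some $\gamma$, and a piece other than a pair of pants is filled by its interior simple closed geodesics. No essential annulus or M\"obius band then has a boundary curve in $\Sigma\setminus P$.

Double $N$ along the complement in $\Sigma$ of a neighbourhood of $P$. The double $N'$ is aspherical, and its boundary consists of incompressible tori and Klein bottles. Put an incompressible torus or Klein bottle in minimal position with respect to the doubling surface. Either it lies in one half, or it is cut into annuli and M\"obius bands parallel to neighbourhoods of curves of $P$. In both cases it is parallel to the boundary. Nor is $N'$ Seifert fibred: the pairs of pants would be horizontal, making $N$ an $I$-bundle over a surface with boundary, and then $\partial N$ would be compressible. So $N'$ is hyperbolic of finite volume, and the doubling reflection can be taken to be an isometry.

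Apply Theorem~\ref{thm:hyp} to $N'$, with both copies of the chosen components as inputs, and with symmetric data. Let $K$ be the resulting invariant spine. By invariance, an arc of the mapping cylinder which starts off the mirror stays off it until it reaches $K$. So $N$ is the mapping cylinder of $N\cap\partial N'\to N\cap K$. The subpolyhedron $N\cap K$ is nonpositively curved.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A nonpositively curved complex is aspherical by the Cartan--Hadamard theorem. Conversely, let $M$ be aspherical. By the Poincar\'e conjecture it is irreducible. Compressing its boundary expresses it as a union of balls and aspherical manifolds with incompressible boundary, joined by 1-handles. Joining spines by arcs preserves nonpositive curvature, so we may assume that $\partial M$ is incompressible. If $M$ is an $I$-bundle over a closed surface, give that surface a nonpositively curved piecewise Euclidean metric, flat if $\chi=0$, and we are done.

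Otherwise cut $M$ along its characteristic two-sided tori and Klein bottles. Each piece is of one of four kinds:
\begin{enumerate}
\item hyperbolic of finite volume;
\item Seifert fibred over an orbifold with $\chi<0$;
\item a twisted $I$-bundle over a torus or Klein bottle;
\item as in Proposition~\ref{prop:double}.
\end{enumerate}
By minimality, the fibres of two pieces of kind (2) are not parallel on a common boundary component.

The \emph{depth} of a piece is its distance, in the dual graph, from the pieces which meet $\partial M$. The outputs of a piece of depth 0 are its components of $\partial M$. The outputs of a piece of depth $k>0$ are the surfaces which it shares with pieces of depth $k-1$. All other boundary components are inputs. Every piece has an output. Pieces of kind (3) have no inputs, and pieces of kind (4) have depth 0.

Choose a slope on each output of each piece of kind (1), (2) or (3). If the piece on the other side is of kind (2), choose its fibre. Otherwise choose any slope, avoiding the fibre direction of the piece itself if it is of kind (2).

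We construct spines by downward induction on the depth. Suppose that the union of the pieces of depth greater than $k$ has a flat spine in which the chosen slopes on its boundary have a common length $R_{k+1}$. At the start this union is empty, and we put $R_{k+1}=1$. On each surface having depth $k$ on both sides, choose a flat metric in which the adjacent fibres have length $R_{k+1}$. This is possible because there are at most two of them and they are not parallel.

All inputs of the pieces of depth $k$ now carry flat metrics. In each piece of kind (2), the fibre has length $R_{k+1}$ on every input. Choose $R_k$ large enough for all these pieces, and apply Theorem~\ref{thm:hyp} or Proposition~\ref{prop:seifert} to them. For a piece of kind (3), use its core surface with a suitably scaled flat metric. By Lemma~\ref{lem:glue} we can glue the pieces of depth $k$ to each other, after which their remaining inputs are still disjointly embedded. We can then glue on the deeper pieces. This completes the inductive step.

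At depth 0 we also use Proposition~\ref{prop:double} for the pieces of kind (4). The proof of Lemma~\ref{lem:glue} is unchanged when the mapping cylinder is taken over a subsurface of the boundary. In the end $M$ is a piecewise linear mapping cylinder over a nonpositively curved complex $K$, and so collapses to $K$.

If every component of $\partial M$ has $\chi=0$, there are no pieces of kind (4), and $K$ is a flat spine. Attach the metric product $\partial M\times[1,\infty)$ to $K$ by $\varphi$. The result is complete and homeomorphic to the interior of $M$. It is locally CAT(0) by Reshetnyak's theorem, since locally we attach finitely many convex Euclidean sets along convex discs. Every face of $K$ has two preimages in $\partial M$, and an edge of degree $k$ is surrounded by $k$ half-spaces. The universal cover of each component of $\partial M\times[1,\infty)$ is a half-space. This proves the remaining assertions.
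\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
A free action on a contractible 2-complex gives cohomological dimension at most 2. Conversely, a group as in the statement is the fundamental group of a compact 3-manifold \cite{Sc}. If its cohomological dimension is at most 2, it is torsion-free and contains no closed aspherical 3-manifold group. By the prime decomposition and the sphere theorem, it is then a free product of a free group and of groups of aspherical manifolds with non-empty boundary. Take a wedge of circles and of the spines given by Theorem~\ref{thm:main}, and pass to the universal cover. Link groups are free products of this kind, by splitting the link along spheres.
\end{proof}

\end{document}
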